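# On the Vanishing Viscosity Limit to Transonic Shocks for Steady 2-D Navier–Stokes Flows in a Divergent Nozzle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that curved transonic shocks in a two-dimensional divergent nozzle are vanishing viscosity limits of steady solutions of the isentropic or isothermal Navier–Stokes equations. The nozzle is a sector of any opening angle and length, with slip walls. The inflow is radial and supersonic. The prescribed receiver pressure varies along the exit by an amount that is small but independent of the viscosity. No spectral hypothesis is made, and the shock need not be weak: the result holds for every adiabatic exponent and every ratio of the two viscosities if the Mach number ahead of the shock is at most 2. The main difficulty is that a viscous profile carries no information on its own position. Following an idea of Fang–Xin and Fang–Gao, we keep the position as an unknown and recover it from solvability conditions for the subsonic flow.

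## 1. Introduction

A gas that enters a divergent nozzle at supersonic speed, and has to leave it at a high pressure, passes through a shock. In the Euler theory the shock is a free boundary, whose position and shape are fixed by the receiver pressure. This paper asks whether steady viscous flows with the same data exist for all small viscosities, and whether they converge to that shock.

The flow is governed by
$$
\operatorname{div}(\rho\mathbf w)=0,\qquad \operatorname{div}(\rho \mathbf w\otimes\mathbf w)+\nabla p=\varepsilon\big(\mu\Delta\mathbf w+(1-\mu)\nabla\operatorname{div}\mathbf w\big).\tag{1.1}
$$
Here $p=p_0\rho^\gamma$ with $\gamma\ge1$. The longitudinal viscosity is $\varepsilon$ and the shear viscosity is $\varepsilon\mu$, where $\mu>0$ is fixed.

Write the polar coordinates as $(R/\sigma,\sigma y)$, with $R=e^{\sigma x}$. The nozzle is
$$\mathcal D=\{0<x<L,\ 0<y<\pi\},$$
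a sector of opening angle $\sigma\pi$. Let $\tau=1/\rho$, regard $p$ as a function of $\tau$, and denote the radial and angular velocities by $u/R$ and $v/R$.

**The problem ⟦NS⟧.** Given a constant $p_e$ and a function $P$ of mean zero, find a solution of (1.1) in $\mathcal D$ such that
$$
\begin{aligned}
&(\tau,u,v)=(1,1,0)&&\text{at }x=0,\\
&v=0,\quad \operatorname{curl}\mathbf w=0&&\text{at }y=0,\pi,\\
&v=0,\quad p-\varepsilon\operatorname{div}\mathbf w=p_e+P(y)&&\text{at }x=L .
\end{aligned}\tag{1.2}
$$

The inflow Mach number $M_0=(\gamma p_0)^{-1/2}$ is assumed larger than 1. The wall conditions express perfect slip.

The inviscid problem of Courant and Friedrichs [3] will be denoted by ⟦E⟧. It asks for a weak solution of (1.1) with $\varepsilon=0$, supersonic ahead of a front $x=\varphi(y)$ and subsonic behind it. It has the same inflow, $v=0$ on the walls, and $p=p_e+P$ at the exit.

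### 1.1. Radial shock solutions and their viscous profiles

Radial Euler flows with the given mass flux satisfy $u=\tau$, $v=0$ and
$$(1-a)\tau'=\sigma\tau,\qquad a=-R^2p'(\tau).\tag{1.3}$$
Their Mach number is $a^{-1/2}$. Let $\tau_-$ be the solution with $\tau_-(0)=1$. It is supersonic, and its Mach number increases with $\sigma x$.

For $x_*\in(0,L)$, let $\tau_+$ be the subsonic solution on $[x_*,L]$ for which $\tau+R^2p(\tau)$ has no jump at $x_*$. Write $a_-<1<a_+$ for the corresponding functions $a$. The exit pressure
$$\mathcal P(x_*)=p(\tau_+(L))$$
is strictly decreasing in $x_*$ (see [3] or Lemma 4.3). We extend $\tau_+$ to a smooth positive function on $[0,L]$, smooth also in $(x_*,\sigma)$, which solves (1.3) near $x_*$ and has $\tau_+(0)=1$.

Put $U_\pm=\tau_\pm(x_*)$. The viscous profile is the decreasing solution of
$$U'=U-U_-+R(x_*)^2\big(p(U)-p(U_-)\big),\qquad U(0)=\tfrac12(U_-+U_+).\tag{1.4}$$
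The function $\Lambda=(U_--U)/(U_--U_+)$ increases from 0 to 1.

### 1.2. The small perturbation problem

Assume that $P$ extends to an even $2\pi$-periodic $C^5$ function, and let $\delta=\|P\|_{C^5}$.

For a normal shock with upstream Mach number $M$, let $\varrho>1$ be the density ratio, and define $\Gamma$ as follows:
$$M^2=\frac{\varrho(\varrho^\gamma-1)}{\gamma(\varrho-1)},\qquad \Gamma=M^2\Big(\frac{\gamma+M^{-2}}{\gamma+1}\Big)^{\gamma+1}.$$
Both $\varrho$ and $\Gamma$ increase with $M$. Our condition on the shock strength is
$$\Gamma\le\Big(\frac{\gamma+3}{\gamma+1}\Big)^{\gamma},\qquad \log\varrho+\frac{\Gamma-1}{4\gamma}<2.\tag{1.5}$$
It holds for every $\gamma\geq 1$ when $M\le2$. Indeed, then $\varrho\le M^2\le4$ and $\Gamma\le4e^{-3/4}<2\le(1+\frac2{\gamma+1})^\gamma$. For $\gamma=7/5$ and $\gamma=5/3$ it holds when $M\le5/2$.

Fix $\gamma,\mu,M_0,L$, a number $\sigma_1\in(0,2)$, and $0<x_1<x_2<L$. Let $M_*$ be the Mach number of $\tau_-$ at $x=x_2$ when $\sigma=\sigma_1$.

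**Theorem 1.1.** *Suppose that $M_*$ satisfies (1.5). There are $\delta_0,C>0$ such that the following holds whenever $0<\sigma\le\sigma_1$, $\delta\le\delta_0$ and*
$$\mathcal P(x_2)+C\delta^2<p_e<\mathcal P(x_1)-C\delta^2.\tag{1.6}$$

*(i) For all sufficiently small $\varepsilon>0$, the problem ⟦NS⟧ has a solution with $\rho,\mathbf w,\operatorname{div}\mathbf w,\operatorname{curl}\mathbf w\in C^1(\overline{\mathcal D})$. There are $x_*\in[x_1,x_2]$ and a function $\varphi^\varepsilon$ such that*
$$|\mathcal P(x_*)-p_e|\le C(\delta^2+\varepsilon),\qquad\|\varphi^\varepsilon-x_*\|_{C^3}\le C(\delta+\varepsilon),$$
$$\Big|(\tau,u,v)-\Big(\tau_-+\Lambda\Big(\frac{x-\varphi^\varepsilon(y)}\varepsilon\Big)(\tau_+-\tau_-)\Big)(1,1,0)\Big|\le C(\delta+\varepsilon)\quad\text{in }\mathcal D.\tag{1.7}$$

*(ii) Every sequence $\varepsilon\to0$ has a subsequence along which these solutions converge to a solution of ⟦E⟧ that is Lipschitz on each side of its front. The convergence holds in $L^q(\mathcal D)$ for all $q<\infty$, and uniformly away from the front and the exit. The functions $\varphi^\varepsilon$ converge to the front in $C^2$.*

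*(iii) Fix $\sigma$ and $p_e\in(\mathcal P(x_2),\mathcal P(x_1))$. If $\delta$ is small enough, the whole family converges. Its limit is the only solution of ⟦E⟧ near the radial shock with exit pressure $p_e$, in the sense of Lemma 7.1.*

**Remark 1.2.** The constants $\delta_0$ and $C$ are uniform as $\sigma\to0$. Since $\mathcal P(x_1)-\mathcal P(x_2)$ is of order $\sigma$, parts (i) and (ii) cover almost flat nozzles with $\delta$ as large as a small multiple of $\sqrt\sigma$.

**Remark 1.3.** Condition (1.5) is used only in Lemma 3.2. The theorem holds for any $M_*$ such that the conclusion of that lemma is true for all Mach numbers in $[M_0,M_*]$. We do not treat curved or no-slip walls, and we do not claim uniqueness for ⟦NS⟧.

The difficulty is the translation invariance of (1.4). A displacement of the layer proportional to $\cos ny$ almost solves the linearized equations whenever $\varepsilon n$ is small. The number of such modes is of order $1/\varepsilon$.

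Fang and Gao [4], building on Fang and Xin [5], met a related degeneracy for Euler shocks under gravity, where the background solution does not locate the front. They keep the position as an unknown, work in Lagrangian coordinates, and solve the supersonic part first. The position then comes from the solvability condition of the elliptic-hyperbolic problem behind the front.

We apply this plan to the viscous layer, one Fourier mode at a time. For $n\ge1$ with $\varepsilon n$ small, the subsonic problem determines the displacement. For $n=0$ it leaves one scalar equation for $x_*$, which is solved last. Two more ingredients are needed. One is an energy identity that excludes steady corrugations on the scale of the layer. The other is a set of norms in which the linearized problem loses neither derivatives nor powers of $\varepsilon$.

The inviscid theory is well developed. Radial shocks go back to [3]. Their stability under changes of the receiver pressure is due to S. Chen [2] and Li–Xin–Yin [15, 16], and three-dimensional perturbations were treated by Weng–Xin [19]. For flat and almost flat nozzles see [4, 5, 20].

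The steady viscous results known to us concern ordinary differential equations. They include the planar profiles of Gilbarg [8], the quasi-one-dimensional models of Hsu–Liu [13] and Hong–Hsu–Liu [12], and the one-dimensional inviscid limit of Fang–Zhao [6].

For time-dependent flows, Goodman–Xin [9] justified the inviscid limit for weak shocks of one-dimensional systems. Guès–Métivier–Williams–Zumbrun [10] treated curved multidimensional shocks on a finite time interval, under an Evans function condition. That condition was studied numerically for large shocks in [14]. The recent papers [1, 18] concern time-dependent limits to planar shocks. To our knowledge, Theorem 1.1 is the first result on the steady inviscid limit to a transonic shock that is not one-dimensional or radial.

We borrow three further devices. The use of an unknown front in a viscous problem, fixed by an extra condition, is from [10]. The weight $1/a$ in Lemma 3.2 is that of Matsumura–Nishihara [17]. The effective viscous flux is used as in Hoff [11].

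### 1.3. Outline of the paper

Section 2 reformulates the problem and states the two theorems behind Theorem 1.1. Section 3 studies a planar layer. Section 4 linearizes about an approximate solution, and Section 5 proves the uniform linear estimate. Section 6 carries out the iteration and finds $x_*$. Section 7 passes to the limit.

Unless stated otherwise, constants are uniform in $\varepsilon$, in the Fourier index, in $x_*\in[x_1,x_2]$ and in $\sigma\in[0,\sigma_1]$. The equations below also make sense for $\sigma=0$.

## 2. The Lagrange transformation and the main results

### 2.1. Reformulation by the Lagrange transformation

Set
$$d=\varepsilon(u_x+v_y),\quad \omega=\varepsilon(v_x-u_y),\quad F=p(\tau)-d/R^2,\quad\Omega=\mu\omega/R^2 .$$
Thus $F=p-\varepsilon\operatorname{div}\mathbf w$ and $\Omega=\varepsilon\mu\operatorname{curl}\mathbf w$. With $\mathbf u=(u,v)$, the system (1.1) becomes
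$$
\begin{gathered}
(u/\tau)_x+(v/\tau)_y=0,\\
(u\partial_x+v\partial_y)\mathbf u-\sigma|\mathbf u|^2(1,0)+R^2\tau\,(F_x+\Omega_y,\ F_y-\Omega_x)=0 .
\end{gathered}\tag{2.1}
$$

Replace $y$ by the stream function $\eta$, defined by $\mathrm d\eta=(u\,\mathrm dy-v\,\mathrm dx)/\tau$. Replace $x$ by a stretched variable $z$:
$$x=x_*+\varepsilon\big(z+\Xi(z,\eta)\big),\qquad z\in[z_0,z_1]:=\Big[-\frac{x_*}\varepsilon,\frac{L-x_*}\varepsilon\Big].$$
The unknown displacement of the layer is
$$\Xi=\sum_{0<\varepsilon n\le k_0}\xi_n\,\chi(\varepsilon nz)\cos n\eta .$$
The number $k_0\in(0,1]$ is chosen in Section 5. The smooth function $\chi$ equals 1 near 0 and is supported in $(-l_0,l_0)$, where $2l_0=\min(x_1,L-x_2)$.

Let $D=\varepsilon\partial_\eta$, $J=1+\Xi_z$ and
$$\mathsf D_x=J^{-1}\partial_z,\quad \mathsf D_\eta=D-(D\Xi)\mathsf D_x,\quad \mathsf D_1=\mathsf D_x-\frac v\tau\mathsf D_\eta,\quad\mathsf D_2=\frac u\tau\mathsf D_\eta .$$
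The operators $\mathsf D_1,\mathsf D_2$ are the Eulerian derivatives $\varepsilon\partial_x,\varepsilon\partial_y$. The equations for $\mathbf X=(\tau,u,v,d,\omega)$ are $N_i(\mathbf X,\Xi)=0$, where
$$
\begin{aligned}
N_1&=\mathsf D_x\tau-\tau d/u,\qquad N_2=\mathsf D_1u+\mathsf D_2v-d,\qquad N_3=\mathsf D_1v-\mathsf D_2u-\omega,\\
N_4&=\partial_z\frac{|\mathbf u|^2}{2R^2}+\tau F_z+\frac{J|\mathbf u|^2}{u}D\Omega-\alpha\Omega_z,\qquad\alpha=\frac{|\mathbf u|^2D\Xi+\tau v}{u},\\
N_5&=\frac u\tau\mathsf D_xv+R^2(\mathsf D_2F-\mathsf D_1\Omega).
\end{aligned}\tag{2.2}
$$
Here $N_4$ is the momentum equation along $\mathbf u$, and $N_5$ is its second component.

All unknowns are taken $2\pi$-periodic in $\eta$, with $\tau,u,d$ even and $v,\omega$ odd. This gives the wall conditions.

Conversely, $N_1=N_2=0$ implies that
$$\mathrm dy=(\tau/u)\,\mathrm d\eta+(v/u)\,\mathrm dx\tag{2.3}$$
is a closed form. With the inflow data we have $y=\eta$ on the entrance and on the walls. So a solution of (2.2) with $\tau,u,J>0$ gives a solution of (1.1) in $\mathcal D$.

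### 2.2. The problem with prescribed mean position

Radial viscous flows satisfy $u=\tau$ and
$$\varepsilon\tau''=(1-a+2\varepsilon\sigma)\tau'-\sigma\tau .$$
Near $\tau_-$, the critical manifold $\tau'=\sigma\tau/(1-a)$ is normally hyperbolic. By Fenichel's theorem [7], a compact part of it persists for small $\varepsilon$ as a locally invariant graph, with any prescribed finite smoothness in $(x,\tau,\sigma,\varepsilon)$. Integrating on this graph gives a solution $\tau^\varepsilon$ on $[0,L]$ with
$$\tau^\varepsilon(0)=1,\qquad \|\tau^\varepsilon-\tau_-\|_{C^j}\le C\varepsilon,$$
where $j$ is as large as we wish. Let $\mathbf X^\varepsilon(x)$ be the corresponding state. It satisfies $N_i(\mathbf X^\varepsilon(x),\Xi)=0$ for every $\Xi$.

The approximate solution is
$$\bar\tau(x,z)=\tau^\varepsilon(x)+\Lambda(z)\big(\tau_+(x)-\tau^\varepsilon(x)\big),\qquad \bar{\mathbf X}=(\bar\tau,\bar\tau,0,\varepsilon\bar\tau_x+\bar\tau_z,0).$$
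It takes the inflow data exactly. We look for $\mathbf X=\bar{\mathbf X}(x,z)+X$, where $X=(\dot\tau,\dot u,\dot v,\dot d,\dot\omega)$ satisfies
$$\dot\tau=\dot u=\dot v=0\ \text{ at }z_0,\qquad\dot v=0\ \text{ at }z_1,\qquad\dot\tau_n(0)=0\ \text{ for }\varepsilon|n|\le k_0.\tag{2.4}$$
A subscript $n$ denotes a Fourier coefficient. Let $\Pi$ be the projection that removes the mean in $\eta$.

**The relaxed problem ⟦RP⟧.** Given $x_*$, find $W=(X,(\xi_n))$ satisfying (2.4) and
$$\mathcal N(W):=\big(N_1,\dots,N_5,\ \Pi F|_{z_1}\big)=\big(0,\dots,0,\ \Pi P(y_W)\big),\tag{2.5}$$
where $y_W=\eta+\int_0^\eta\Pi(\tau/u)|_{z_1}$.

For a solution, (2.3) shows that $y_W$ is the coordinate $y$ on the exit. Hence it solves ⟦NS⟧ with $p_e$ replaced by some constant $\mathcal P^\varepsilon(x_*)$. The solvability condition for ⟦NS⟧ is
$$\mathcal P^\varepsilon(x_*)=p_e.\tag{2.6}$$

### 2.3. Main results

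Fix $c>0$ such that $3c$ is a lower bound for $1/\mu$, for $1-a_-$ on $[0,L]$, and for $a_+-1$ on $[x_*,L]$. Then $U$ and its derivatives approach their limits like $e^{-3c|z|}$. Define
$$m=\min(1,e^{cz}),\qquad \ell=\begin{cases}1,&z\le0,\\ e^{-cz}+e^{-c(z_1-z)},&z>0.\end{cases}$$
The weight $m$ forces decay upstream, and $\ell$ marks the shock layer and the exit layer. With $\langle n\rangle=1+|n|$, put
$$b_n=\ell+\varepsilon\langle n\rangle,\qquad b^\flat_n=\min(1,b_n),\qquad b_n^\sharp=\ell+\varepsilon^2\langle n\rangle^2 .$$
For $w\in\{1,b^\flat,b,b^\sharp\}$ let
$$|f|_w=\sum_{n\in\mathbb Z}\langle n\rangle^2\sup_z\frac{|f_n(z)|}{w_n(z)} .$$
With $\nabla=(\partial_z,D)$, the norm of the unknown is
$$\|W\|=\Big|\frac Xm\Big|_1+\Big|\frac{(\dot\tau_z,\nabla\dot u,\nabla\dot v,\dot d,\dot\omega)}m\Big|_{b^\flat}+\Big|\frac{\nabla X}m\Big|_b+\sum_n\langle n\rangle^2\varepsilon n|\xi_n| .$$
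The elements with $C^1$ coefficients, the stated parity, (2.4) and finite norm form a Banach space.

For data $f=(f_1,\dots,f_6)$ with the parity of $\mathcal N$, where $f_6=f_6(\eta)$ has mean zero, set
$$\|f\|=\Big|\frac{(f_1,f_2,f_3)}m\Big|_{b^\flat}+\Big|\frac{(f_4,f_5)}m\Big|_b+|f_6|_1+\inf_{f_4=\partial_zf^a+f^b}\Big(\Big|\frac{f^a}m\Big|_1+\Big|\frac{f^b}m\Big|_{b^\sharp}\Big).$$
The last term reflects Bernoulli's law. Let $\mathcal L$ be the derivative of $\mathcal N$ at $W=0$.

**Theorem 2.1.** *Suppose that $M_*$ satisfies (1.5). For a suitable $k_0$ and all small $\varepsilon$, the equation $\mathcal LW=f$ has a unique solution, and $\|W\|\le C\|f\|$.*

**Theorem 2.2.** *Under the same assumption, for small $\delta$ and $\varepsilon$, the problem ⟦RP⟧ has a unique solution with $\|W\|\le C(\delta+\varepsilon)$. The function $\mathcal P^\varepsilon$ is continuous on $[x_1,x_2]$, and*
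$$|\mathcal P^\varepsilon-\mathcal P|\le C(\delta^2+\varepsilon).\tag{2.7}$$

## 3. A preliminary: steady perturbations of a planar layer

In Sections 3–5 we drop the dots in the linear equations. There $\tau,u,d$ are the real amplitudes of $\cos n\eta$, and $v,\omega$ are those of $\sin n\eta$. We write $k=\varepsilon n$ and
$$Q=-a\tau-d,\qquad G=Q+u,\qquad\Phi=Q+\tau,\qquad t=v-\mu\omega .$$

In this section $a=-R(x_*)^2p'(U)$ and $H=(\tau-u)/U$. The linearization about the planar profile, derived in Lemma 4.2, is
$$\tau'=d+U'H,\quad u'=d-kv,\quad v'=\omega-ku,\quad G'=U'H-\mu k\omega,\quad t'=kQ.\tag{3.1}$$
Put $g=-U'H$. An equivalent form is
$$
\begin{gathered}
\Phi'=kt-2g,\qquad t'=k(\Phi-\tau),\qquad\tau'=(1-a)\tau-\Phi-g,\\
G'=-g-\mu k\omega,\qquad\mu\omega'=\omega-kG,\qquad UH=\Phi-G .
\end{gathered}\tag{3.2}
$$

**Lemma 3.1.** *Let $k>0$, and consider (3.1) with $U'=0$ and a constant $a>0$.*

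*(a) Two characteristic exponents are real, positive and larger than $\min(1-a,1/\mu)$. The other three have negative real parts.*

*(b) A decaying solution on $[0,\infty)$ with $\tau=u=v=0$ at 0 vanishes. So does a decaying solution on $(-\infty,0]$ with $Q=v=0$ at 0.*

*Proof.* The system (3.2) splits. The pair $(G,\omega)$ has exponents $\lambda_-<0$ and $\lambda_+>1/\mu$, the roots of $\mu\lambda^2-\lambda-\mu k^2$.

The other exponents solve $(\lambda^2-k^2)(\lambda+a)=\lambda^2$. This cubic has a root $\lambda_1>k$, and the equation gives $\lambda_1+a>1$. The remaining roots have sum $1-a-\lambda_1<0$ and product $k^2a/\lambda_1>0$. This proves (a).

For (b), integrate the identity
$$\Big(\tfrac12(u^2+v^2+a\tau^2)+Qu-\mu\omega v\Big)'+d^2+\mu\omega^2=0 .$$
In both cases it gives $d=\omega=0$. Then (3.1) and the decay give $\tau=Q=G=t=0$. ∎

**Lemma 3.2.** *If the upstream Mach number $M$ of the profile satisfies (1.5), then (3.1) has no nonzero bounded solution on $\mathbb R$, for any $k>0$.*

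*Proof.* By Lemma 3.1(a), a bounded solution decays exponentially at both ends. After scaling $U$, we may assume $U_-=1$. With $A=1/(\gamma M^2)$ we then have
$$q:=-U'=1+A-U-AU^{-\gamma},\qquad a=\gamma AU^{-\gamma-1}.$$
The maximum of $(1+A-V)V^\gamma/A$ over $V>0$ is $\Gamma$. Take $V=U$, and then $V=\frac{\gamma+3}{\gamma+1}U$ together with (1.5). This gives
$$\frac q{aU}\le\frac{\Gamma-1}\gamma,\qquad h:=\frac{(\gamma+1)q}{2U}\le1.\tag{3.3}$$

The first line of (3.2) implies
$$-t''+(1-a)t'+k^2t+ka\Phi=kg.\tag{3.4}$$
Multiply by $t/a$ and integrate. We have $(1/a)'=-2h/a$ and
$$\int k\Phi t=\int\Phi(\Phi'+2g)=2\int qUH^2+2\int gG .$$
Therefore
$$\int\frac1a\Big[(t'-ht)^2+h(1-h)t^2+\Big(kt-\frac g2\Big)^2\Big]+\int\Big(2-\frac q{4aU}\Big)qUH^2+2\int gG=0.\tag{3.5}$$

Let $\theta=\lambda_+/(\lambda_+-\lambda_-)\in(0,1)$. Solving the equations for $(G,\omega)$ gives
$$G(z)=-\theta\int_{-\infty}^ze^{\lambda_-(z-\zeta)}g\,\mathrm d\zeta+(1-\theta)\int_z^\infty e^{\lambda_+(z-\zeta)}g\,\mathrm d\zeta .$$
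Hence $-2\int gG$ is the quadratic form in $g$ with kernel $\theta e^{\lambda_-|z-\zeta|}-(1-\theta)e^{-\lambda_+|z-\zeta|}$. This kernel has modulus at most 1, so
$$-2\int gG\le\Big(\int q|H|\Big)^2\le\int\frac qU\int qUH^2=\log\varrho\int qUH^2 .$$
Now (1.5), (3.3) and (3.5) force $H=0$ and $t=0$. Then (3.4) gives $\Phi=0$, and (3.2) gives $\tau=G=\omega=0$. ∎

## 4. The initial approximation

From now on the coefficients of the linear equations are evaluated at $x=x_*+\varepsilon z$, and a prime is the total derivative in $z$. We put $a=-R^2p'(\bar\tau)$ and $H=(\tau-u)/\bar\tau$. We also use the momentum flux
$$S(x,z)=\bar\tau+R^2p(\bar\tau)-\bar\tau_z .$$

### 4.1. The error of the approximation

**Lemma 4.1.** $\|\mathcal N(0)\|\le C\varepsilon$.

*Proof.* Only $N_4$ is nonzero. As a function of the two variables $(x,z)$, with $'=\varepsilon\partial_x+\partial_z$, it equals
$$\frac{\bar\tau}{R^2}\Big[\bar\tau'-\varepsilon\sigma\bar\tau+R^2\big(p(\bar\tau)-\bar\tau'/R^2\big)'\Big]=:\frac{\bar\tau}{R^2}\,(S_z+\varepsilon T).\tag{4.1}$$
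Since $\tau^\varepsilon$ is exact, $T$ and $T_x$ are $O(e^{-3c|z|})$ for $z\le0$. Since $\tau_+$ solves (1.3), they are $O(e^{-3cz}+\varepsilon)$ for $z\ge0$ and $x\ge x_*$.

Moreover $S_{xz}=O(e^{-3c|z|})$, and (1.4) gives $S_z(x_*,z)=O(\varepsilon e^{-3c|z|})$. So on $x=x_*+\varepsilon z$,
$$|N_4|\le C\varepsilon\big(e^{-2c|z|}+\varepsilon\mathbf 1_{z>0}\big).$$
Take $f^a=\int_{z_0}^zN_4$ and $f^b=0$. ∎

### 4.2. The linearized equations

The operator $\mathcal L$ acts on each Fourier mode separately. For the mode $n\geq0$, write $\xi=\xi_n$, $s=k\xi$ and $b=b_n$, with $\xi=0$ if $n=0$ or $k>k_0$. Let
$$\mathcal E(z)=\sum_{i\le5}|f_i|+\varepsilon|X|+k|s|mb .$$

**Lemma 4.2.** *The equation $\mathcal LW=f$ has the form*
$$
\begin{aligned}
\tau'&=d+\bar\tau'H+f_1+O(k|s|mb),\\
u'&=d-kv+f_2+O(k|s|mb),\\
v'&=\omega-ku+sU'+f_3+O(k|s|mb),\\
G'&=U'H-\mu k\omega-\varepsilon\xi S_{xz}+O(\mathcal E),\\
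t'&=kQ+sU'+O(\mathcal E),
\end{aligned}\tag{4.2}
$$
*with $Q(z_1)=R(L)^2f_6$ if $n\ge1$. Consequently*
$$
\begin{aligned}
\bar\tau H'&=kv+O(\mathcal E),&\Phi'&=kt+2U'H-\varepsilon\xi S_{xz}+O(\mathcal E),\\
\mu\omega'&=\omega-kG+O(\mathcal E),\qquad&\tau'&=(1-a)\tau-\Phi+U'H+O(\mathcal E).
\end{aligned}\tag{4.3}
$$
*For $n\ge1$ and $z\ge0$, the Bernoulli variable $B=\bar\tau G/R^2$ satisfies*
$$B'+\frac{\mu k\bar\tau\omega}{R^2}=f_4+\frac{U'\Phi-\varepsilon\xi\bar\tau S_{xz}}{R^2}+O\Big(\varepsilon|d|+(\varepsilon^2+k\ell)(|X|+|s|)\Big).\tag{4.4}$$

*Proof.* First vary $X$. The variation of $F$ is $Q/R^2$, and $N_1,N_2,N_3,N_5$ give the stated terms directly. The variation of $N_4$ is
$$B'+R^{-2}\big(-\bar\tau'Q+R^2\bar F'\tau+\mu k\bar\tau\omega\big).$$
By (4.1), $R^2\bar F'=-\bar\tau'+O(\varepsilon)$. Also $\bar\tau'=U'+O(\varepsilon)$. This gives the equation for $G$.

For (4.4), use instead the exact formula
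$$-\bar\tau'Q+R^2\bar F'\tau=\bar\tau'd-(\bar\tau''-2\varepsilon\sigma\bar\tau')\tau .$$
Since $U''=(1-a)U'+O(\varepsilon\ell)$, this equals $-U'\Phi+O(\varepsilon|d|+(\varepsilon^2+\varepsilon\ell)|X|)$.

Next vary $\Xi$. On functions of $(x,z)$ we have $\mathsf D_x=\varepsilon\partial_x+J^{-1}\partial_z$ and $\mathsf D_\eta=-J^{-1}(D\Xi)\partial_z$. So the variations of $N_1,N_2,N_3,N_5$ are
$$-\Xi_z\bar\tau_z,\qquad-\Xi_z\bar\tau_z,\qquad(D\Xi)\bar\tau_z,\qquad-(D\Xi)R^2\bar F_z .$$
Both $\bar\tau_z$ and $-R^2\bar F_z$ equal $U'+O(\varepsilon e^{-2c|z|})$.

The variation of $N_4$ is $\varepsilon\Xi$ times the $x$-derivative of (4.1), plus $\varepsilon\Xi_z\big(\partial_x(\bar\tau^2/2R^2)+\bar\tau\bar F_x\big)$. As in Lemma 4.1, this equals
$$\varepsilon\Xi\,\bar\tau S_{xz}/R^2+O\big(\varepsilon|s|(e^{-2c|z|}+\varepsilon\mathbf 1_{z>0})\big).$$
Finally, $|\chi(kz)-1|+|\chi'(kz)|\le Ck|z|$. So in every term that decays like $e^{-2c|z|}$ we may replace $\chi$ by 1, with an error $O(k|s|e^{-c|z|})$. ∎

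### 4.3. The free boundary problem for the linearized Euler system

In the coordinates $(x,\eta)$ the Euler equations are
$$(\tau/u)_x=(v/u)_\eta,\qquad v_x+R^2p_\eta=0,\qquad\Big(\frac{|\mathbf u|^2}{2R^2}+i(\tau)\Big)_x=0,\tag{4.5}$$
where $i'(\tau)=\tau p'(\tau)$. The jump conditions on $x=\varphi(\eta)$ are
$$[\tau/u]+\varphi'[v/u]=0,\quad[u+R^2p\tau/u]+\varphi'[R^2pv/u]=0,\quad[v]=\varphi'R^2[p].\tag{4.6}$$

At the radial shock, $R^2[p]=U_--U_+$. By (1.3), $(\tau_\pm+R^2p)_x=\sigma\tau_\pm+2\sigma R^2p$, so
$$[(\tau_\pm+R^2p)_x]=\sigma(U_--U_+).\tag{4.7}$$
Displace the front by $\phi\cos n\eta$ and keep the upstream flow fixed. With $\beta^2=a_+/(a_+-1)$ and $\beta>1$, the linearized problem on $[x_*,L]$ is
$$
\begin{gathered}
\tau_+H_x=nv,\qquad v_x=nQ,\qquad(\tau_+G/R^2)_x=0,\qquad Q=\beta^2(G+\tau_+H),\\
(H,v,G)(x_*)=-(U_--U_+)\,\phi\,(0,n,\sigma).
\end{gathered}\tag{4.8}
$$

**Lemma 4.3.** *If $n\ge1$ or $\sigma>0$, the solution of (4.8) has $Q(L)=-c_n\phi$ with $c_n>0$. In particular, $Q(L)=0$ only for the zero solution.*

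*Proof.* Take $\phi=-1$. Then $G\ge0$, and $G>0$ if $\sigma>0$. The system for $(H,v)$ has nonnegative coefficients, source and initial values. Hence $H\ge0$, and $H(L)>0$ if $n\ge1$. Thus $Q(L)>0$. ∎

For $n=0$ this gives $R(L)^2\mathcal P'(x_*)=-c_0$, where $c_0$ is comparable to $\sigma$.

## 5. Uniform solvability of the linearized problem

We prove Theorem 2.1. Each mode is a linear system of ordinary differential equations with as many side conditions as free constants. The number is three if $n=0$, six if $0<k\le k_0$, and five if $k>k_0$.

So it suffices to prove the a priori estimate
$$Z\le C\|f\|.\tag{5.1}$$
Here $Z$ and $\|f\|$ are the norms of a single mode, without the factor $\langle n\rangle^2$. Summation over $n$ then gives the theorem.

### 5.1. Low frequencies: determining the displacement

**Lemma 5.1.** *For $0<k\le k_0$, we have $Z\le CE$ with $C$ independent of $k_0$, where*
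$$E=\|f\|+kZ+Y,\qquad Y=\varepsilon|\xi|+\sup_z\frac{\varepsilon|X|}{mb}.$$

*Proof.* We have $\mathcal E+|\varepsilon\xi S_{xz}|\le CEmb$.

**Step 1. The supersonic side.** For $z\le0$, every term $kX$ is $O(Em)$. Since $H(z_0)=0$, (4.3) gives $H=O(Em)$, and then $\Phi=\Phi(z_0)+O(Em)$. Since $\tau(0)=0$,
$$\tau(z)=\int_z^0\exp\Big(-\int_z^\zeta(1-a)\Big)\big(\Phi(z_0)+O(Em(\zeta))\big)\,\mathrm d\zeta .$$
The exponential lies between $e^{-(\zeta-z)}$ and $Ce^{-2c(\zeta-z)}$. The condition $\tau(z_0)=0$ therefore gives $\Phi(z_0)=O(Em(z_0))$. Thus $H,\Phi,\tau,G$ are $O(Em)$ for $z\le0$.

**Step 2. The elliptic part on the subsonic side.** For $z\ge0$, forward integration of (4.3) gives $H,\Phi,\tau=O(E(1+z))$. Hence $U'H$, $U'\Phi$ and $(a-a_+)\tau$ are $O(E\ell)$. Put
$$\tilde\tau=\tau+\frac\Phi{a_+-1},\qquad\tilde t=t-s(U-U_+),$$
so that $Q=\beta^2\Phi-\tilde\tau$. Then
$$\tilde\tau'=-(a_+-1)\tilde\tau+O(Eb+k|t|),\qquad\text{so}\qquad|\tilde\tau|\le C\big(Eb+k\sup|t|\big)\le CE.\tag{5.2}$$
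It follows that $\psi_\pm=\tilde t\pm\beta\Phi$ satisfy
$$\psi_\pm'=\pm k\beta\psi_\pm+O(Eb).$$

Step 1 and the exit condition give $\psi_+-\psi_-=O(E)$ at both $z=0$ and $z=z_1$. Also $\int_0^{z_1}e^{-k|z-\zeta|}b\,\mathrm d\zeta\le C$. Therefore
$$|\psi_-(z_1)|\le e^{-kz_1}|\psi_-(0)|+CE,\qquad|\psi_+(0)|\le e^{-kz_1}|\psi_+(z_1)|+CE .$$
Since $kz_1\ge L-x_2$, all four end values are $O(E)$. Hence $\tilde t,\Phi,\tau=O(E)$ on $[0,z_1]$.

**Step 3. Vorticity and Bernoulli's law.** The function $\tilde\omega=\omega-kG$ satisfies $\mu\tilde\omega'=\tilde\omega+O(Eb)$. The condition $v(z_1)=0$ gives $\tilde\omega(z_1)=O(E)$. Backward integration yields $\tilde\omega=O(Eb)$ on $[0,z_1]$.

The last term in (4.4) has norm at most $CkZ$ in $L^1(0,z_1)$. Up to this term, (4.4) reads
$$B'+\mu k^2B=\partial_zf^a+O(Eb^\sharp),\qquad f^a=O(E).$$
We have $B(0)=O(E)$ and $\int_0^ze^{-\mu k^2(z-\zeta)}b^\sharp\,\mathrm d\zeta\le C$. Integrating the term $\partial_zf^a$ by parts, we obtain $B,G=O(E)$. Hence $\omega=O(Eb)$.

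**Step 4. The solvability condition.** Return to $z\le0$. Backward integration gives $\omega=O(Em)$. Since $v(z_0)=0$, the equation for $t$ gives $t=s(U-U(z_0))+O(Em)$. Thus
$$\tilde t(0)=s\big(U_+-U(z_0)\big)+O(E).$$
The subsonic problem has already fixed $\tilde t(0)=O(E)$. Therefore $s=O(E)$, and $X=O(Em)$ everywhere.

Now (5.2) improves to $\tilde\tau=O(Eb)$. Equations (4.2) and (4.3) then show that $d$, $\omega$ and $X'$ are $O(Emb)$. For $d'$ we use $d=-a\tau-Q$ and $a'=O(b)$. ∎

Fix $k_0$ so small that the term $kZ$ can be absorbed. Since $Y\le CZ/n$, the estimate (5.1) follows for $n_0\le n\le k_0/\varepsilon$, with $n_0$ a fixed large integer.

**Lemma 5.2.** *The estimate (5.1) holds for $0\le n<n_0$ and small $\varepsilon$.*

*Proof.* First let $n=0$, so that $v=\omega=s=0$. Put $E=\|f\|+\varepsilon Z$. Step 1 above is unchanged. For $z\ge0$, forward integration of (4.3) gives
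$$|X(z)|\le CE+C\varepsilon\int_0^z|X| .$$
Since $\varepsilon z_1\le L$, Gronwall's inequality gives $X=O(E)$. The bounds for $d$ and $X'$ follow from (5.2) as before, and $\varepsilon Z$ is absorbed.

Now fix $n\ge1$ and suppose that (5.1) fails. Then there is a sequence with $\varepsilon\to0$, $Z=1$ and $\|f\|\to0$. We may assume that $x_*$ and $\sigma$ converge and that $\varepsilon\xi\to\phi$. By Lemma 5.1 it suffices to show that $Y\to0$.

Let $I$ be the interval $\{z>0:\ \ell\le\sqrt\varepsilon\}$. Outside $I$ we have $\varepsilon|X|/(mb)\le C\sqrt\varepsilon$. On $I$ we have $|X'|\le C(\ell+\varepsilon)$ and $\int_I\ell\le C\sqrt\varepsilon$. So a subsequence of $X|_I$, as a function of $x$, converges uniformly to a Lipschitz function on $[x_*,L]$ with $d=\omega=0$.

Divide the equations for $H$, $t$ and $B$ by $\varepsilon$ and pass to the limit in distributions. This gives the first line of (4.8).

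Next integrate the equations for $H$, $t$ and $G$ from $z_0$ to the left end of $I$. Their values at $z_0$ tend to zero, as do the integrals of $\mathcal E$, $k|X|$ and hence $|U'H|$. Also $s\to n\phi$, and $\int S_{xz}\,\mathrm dz$ tends to (4.7). This gives the initial values in (4.8).

Finally, between $I$ and $z_1$ the variation of $\Phi$ tends to zero. On $[z_1/2,z_1]$ we have $\tilde\tau'=-(a_+-1)\tilde\tau+o(1)$, so $\tilde\tau\to0$ near the exit. Hence the limit has $Q(L)=0$.

By Lemma 4.3, both $\phi$ and the limit vanish. Thus $Y\to0$. ∎

### 5.2. High frequencies

Let $k\ge k_1$, with $k_1$ large, and put $E=\|f\|+Z/k$. Now $\xi=0$, $b^\flat=1$, and $b$ is comparable to $k$. The last two equations of (4.2) give
$$(Q\pm\mu\omega)'=\mp k(Q\pm\mu\omega)+O(kEm).$$
Hence
$$Q+\mu\omega=A_0e^{-k(z-z_0)}+O(Em),\qquad Q-\mu\omega=A_1e^{-k(z_1-z)}+O(Em),$$
where $|A_0|\le CZm(z_0)$ and $|A_1|\le CZ$.

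The first equation of (4.2) is
$$\tau'=(\bar\tau'/\bar\tau-a)\tau-Q+O(Em),\qquad\tau(z_0)=0 .$$
Here $a$ has a positive lower bound, and integrating the two exponentials gains a factor $1/k$. So $\tau=O(Em)$. The exit condition on $Q$ gives $A_1=O(E)$. Therefore
$$(u-v)'=k(u-v)-\tfrac12(1+\mu^{-1})A_0e^{-k(z-z_0)}+O(Em).$$
Integrate backward from $z_1$ and use $(u-v)(z_0)=0$. This gives $A_0=O(Em(z_0))$, so $Q,\omega,d=O(Em)$.

We now have $(u\pm v)'=\mp k(u\pm v)+O(Em)$. The conditions $(u+v)(z_0)=0$ and $v(z_1)=0$ give $ku,kv=O(Em)$. The derivative bounds follow from (4.2). Thus $Z\le CE$, which is (5.1) when $k_1$ is large.

### 5.3. Intermediate frequencies

For $k_0<k\le k_1$, the weights $b^\flat,b,b^\sharp$ are comparable to 1, and it suffices to bound $|X|/m$.

Suppose that the estimate fails along a sequence $\varepsilon\to0$. Normalize so that $\max|X|/m=1$, attained at a point $\zeta$, while $\|f\|\to0$. A subsequence of $X(\zeta+\cdot)/m(\zeta)$ converges locally uniformly to a nonzero solution of a limit problem with $k>0$. There are three cases.

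- If $\zeta$ stays bounded, the limit is a translate of a bounded solution of (3.1). Lemma 3.2 excludes it.
- If $\zeta\to-\infty$, the limit solves a constant system with $1-a\ge3c$ and is bounded by $e^{cz}$. It is defined on $\mathbb R$, or on a right half-line with $\tau=u=v=0$ at the endpoint. By Lemma 3.1(a) it vanishes in the first case and decays in the second. Lemma 3.1(b) then excludes the second.
- If $\zeta\to+\infty$, the limit is a bounded solution of a constant system. It is defined on $\mathbb R$, or on a left half-line with $Q=v=0$ at the endpoint. Lemma 3.1 again excludes both.

This completes the proof of Theorem 2.1. ∎

## 6. The nonlinear iteration and the position of the shock

**Lemma 6.1.** *For $w\in\{1,b^\flat,b,b^\sharp\}$,*
$$|fg|_w\le|f|_1|g|_w,\qquad|fg|_{b^\sharp}\le4|f|_b|g|_b,\qquad|Df|_{b^\sharp}\le C|f|_{b^\flat}.$$
*Suppose that $\Psi(z,\eta,f)$ is periodic in $\eta$ and has bounded derivatives in $(\eta,f)$ up to order four. Then, for real $f$, the norm $|\Psi(\cdot,\cdot,f)|_1$ is bounded in terms of $|f|_1$ and those bounds.*

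*Proof.* Let $n=j+l$. Each weight satisfies
$$\langle n\rangle^2w_j/w_n\le\max(\langle n\rangle,\langle j\rangle)^2\le\langle j\rangle^2\langle l\rangle^2 .$$
Likewise $\langle n\rangle b_j/b_n\le\langle j\rangle\langle l\rangle$. Together with $\varepsilon|n|b_n^\flat\le b_n^2\le4b_n^\sharp$, these give the three inequalities.

The norm $|f|_0=\sum_n\sup_z|f_n|$ is an algebra norm, bounded by $C\sup_z\|f\|_{C^2_\eta}$. The norm $|f|_1$ controls $\sup_z\|f\|_{C^2_\eta}$ and is equivalent to $|f|_0+|f_{\eta\eta}|_0$. The last claim follows by the chain rule. ∎

Applying the last claim to the derivatives of $\Psi$ gives the corresponding Lipschitz and Taylor estimates.

**Lemma 6.2.** *On a ball $\|W\|\le r_0$, with $r_0$ independent of $\varepsilon$, the map $\mathcal N$ is $C^2$ with uniformly bounded derivatives.*

*Proof.* The definition of $\Xi$ gives
$$|\varepsilon\Xi|_1+|\nabla\Xi|_1+|\partial_zD\Xi|_b\le C\|W\| .$$
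So $\tau,u,J$ have positive lower bounds when $r_0$ is small. By Lemma 6.1, smooth functions of $(x,\mathbf X,\nabla\Xi)$ are bounded multipliers for all four weights.

Each term of $N_1,N_2,N_3$ is such a multiplier times one of $\tau_z,\nabla u,\nabla v,d,\omega$. Each term of $N_4,N_5$ is such a multiplier times $\varepsilon$ or a component of $\nabla\mathbf X$. Moreover
$$N_4=\partial_z\Big(\frac{|\mathbf u|^2}{2R^2}+i(\tau)-\frac{\tau d}{R^2}-\alpha\Omega\Big)+\Big(\frac{\tau_zd}{R^2}+\alpha_z\Omega+\frac{J|\mathbf u|^2}uD\Omega\Big).\tag{6.1}$$
The first bracket is bounded in $|\cdot|_1$, and the second in $|\cdot|_{b^\sharp}$. This gives the required bounds, apart from the factor $m$.

To obtain that factor, subtract $N_i(\mathbf X^\varepsilon(x),\Xi)=0$, treating the two brackets in (6.1) separately. By the fundamental theorem of calculus, every term then contains one factor $\mathbf X-\mathbf X^\varepsilon(x)$ or a derivative of it. This factor is the sum of $X$ and $\bar{\mathbf X}-\mathbf X^\varepsilon$. Both are bounded in the first three terms of the norm $\|\cdot\|$, because $\Lambda=O(e^{3cz})$.

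Differentiation in $W$ preserves this structure. The exit component is covered by Lemma 6.1. ∎

*Proof of Theorem 2.2.* Write (2.5) as
$$W=\mathcal L^{-1}\Big(\mathcal LW-\mathcal N(W)+\big(0,\dots,0,\Pi P(y_W)\big)\Big).\tag{6.2}$$
By Lemma 6.1, the term $\Pi P(y_W)$ has norm and Lipschitz constant at most $C\delta$. By Lemmas 4.1 and 6.2 and Theorem 2.1, on the ball of radius $r$ the right side has norm at most $C(\varepsilon+\delta+r^2)$ and Lipschitz constant at most $C(\delta+r)$. It is therefore a contraction of the ball whose radius is a large fixed multiple of $\delta+\varepsilon$.

The term $\Pi P(y_W)$ has no zero mode. So (6.2) shows that the zero mode of $W$ is $O(\varepsilon+\delta^2)$. The mean of $F|_{z_1}$ in $\eta$ is then $\mathcal P(x_*)+O(\varepsilon+\delta^2)$. The mean of $P(y_W)$ is $O(\delta\|W\|)$, since $P$ has mean zero. This proves (2.7).

For continuity, fix $\varepsilon$ and take a convergent sequence of values $x_*$. The norm bound gives a subsequence along which $(\xi_n)$ converges and $X$, $X_\eta$ converge uniformly. The system (2.2) can be solved for $X_z$, so $X_z$ converges uniformly as well. By Fatou's lemma the limit lies in the same ball, and it solves ⟦RP⟧. Uniqueness in that ball shows that $\mathcal P^\varepsilon$ is continuous. ∎

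*Proof of Theorem 1.1(i).* By (1.6) and (2.7), $\mathcal P^\varepsilon(x_2)<p_e<\mathcal P^\varepsilon(x_1)$ for small $\varepsilon$. So (2.6) has a root $x_*$, and we obtain a solution of ⟦NS⟧.

Put $\varphi^\varepsilon=x_*+\varepsilon\Xi(0,\cdot)$. The bound on $\|W\|$ gives the $C^3$ estimate and
$$|X|+|X_\eta|\le C(\delta+\varepsilon)m,\qquad|X_z|+|\dot d|+|\dot\omega|\le C(\delta+\varepsilon)m(\ell+\varepsilon).\tag{6.3}$$
By (2.3), $|y-\eta|\le C\varepsilon(\delta+\varepsilon)(1+|z|)$. Hence
$$\frac{x-\varphi^\varepsilon(y)}\varepsilon=z+O\big((\delta+\varepsilon)(1+|z|)\big).\tag{6.4}$$
Since $\Lambda'$ decays exponentially, (1.7) follows. ∎

## 7. The inviscid limit

*Proof of Theorem 1.1(ii).* Along a subsequence, $x_*$ converges and $\varphi^\varepsilon\to\varphi$ in $C^2$. The map $(x_*+\varepsilon z,\eta)\mapsto(x,y)$ has derivative $I+O(\delta+\varepsilon)$.

By (6.3) and (6.4), the solutions converge to the radial supersonic flow locally uniformly in $\{x<\varphi\}$. Along a further subsequence they converge locally uniformly in $\{\varphi<x<L\}$. The limit satisfies
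$$\|(\tau,u,v)-(\tau_+,\tau_+,0)\|_{W^{1,\infty}(\{x>\varphi\})}+\|\varphi-x_*\|_{W^{2,\infty}}\le C\delta .\tag{7.1}$$
In particular it is subsonic behind the front.

The solutions are uniformly bounded, and $d,\omega\to0$ in $L^1$. So the convergence holds in every $L^q$ with $q<\infty$, and the limit is a weak solution of the Euler system. It satisfies the inflow and wall conditions.

It remains to show that the exit layer does not change the pressure. On $L-l_0\le x\le L$ we have $\Xi=0$ and $D\mathbf X=O(\varepsilon)$. Put $j=u/\tau$. The equations $N_1=N_2=0$ and the first momentum equation in (2.1) give
$$\tau_z=d/j,\qquad j_z=O(\varepsilon),\qquad ju_z+R^2F_z=O(\varepsilon).$$
Therefore
$$d_z=\big(j+R^2p'(\tau)/j\big)d+O(\varepsilon).$$
The coefficient equals $1-a_++O(\delta+\varepsilon)\le-c$, and $d=O(\varepsilon)$ at $x=L-l_0$. Hence $d$ and $\tau_z$ are $O(\varepsilon)$ up to the exit.

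So $p$ is uniformly Lipschitz in $(x,y)$ near the exit, and $p=p_e+P+O(\varepsilon)$ on it. The limit solves ⟦E⟧. ∎

The last step is local uniqueness for the Euler problem. Results of this kind are in [2, 15, 16]. We give a proof in the class provided by (7.1).

**Lemma 7.1.** *Fix $\sigma>0$ and $p_e=\mathcal P(\bar x)$, with $\bar x\in(0,L)$. There is $\delta_1>0$ with the following property. If $\delta\le\delta_1$, then ⟦E⟧ has at most one solution with upstream flow $\tau_-$ for which the left side of (7.1), with $x_*=\bar x$, is at most $\delta_1$.*

*Proof.* Constants may depend on $\sigma$ and $\bar x$ here. Use the coordinates $(x,\eta)$ and reflect across the walls, where $v=0$ and, by (4.6), $\varphi'=0$.

Let $V=(V_1,V_2,V_3)$ be the deviations of $p$, $v/u$ and $|\mathbf u|^2/(2R^2)+i(\tau)$ from the radial subsonic flow. By (4.5), $V_3$ depends only on $\eta$, and $(V_1,V_2)$ solves a first-order elliptic system that contains no derivative of $V_3$. Since $a_+\ne1$, the conditions (4.6) determine $V$ on the front as a smooth function of $(\varphi,\varphi')$.

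Take two solutions, and map each subsonic region affinely in $x$ onto $\bar x<x<L$. Let $\dot V,\dot\varphi$ be the differences, and put
$$\mathcal Z=\|(\dot V_1,\dot V_2)\|_{H^1}+\|\dot V_3\|_{H^{1/2}}+\|\dot\varphi\|_{H^{3/2}} .$$
The differences solve the linearization at the radial shock, whose Fourier modes are (4.8) with $Q(L)=0$, up to errors. The errors are at most $C\delta_1\mathcal Z$, in $L^2$ in the interior and in $H^{1/2}$ on the two ends.

On the front, this holds because Lipschitz functions are multipliers on $H^{1/2}$. On the exit, it holds because (2.3) bounds the difference of the two functions $P(y(\eta))$ in $H^1$ by $C\delta\|\dot V(L,\cdot)\|_{L^2}$.

The linearized jump conditions express $\dot V_1$ and $\dot V_3$ through $\dot\varphi$, and $\dot\varphi'$ through $\dot V_2$. The $H^1$ estimate for the elliptic system, with $\dot V_1$ given on both ends, yields for every solution of the inhomogeneous linear problem
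$$\mathcal Z\le C\big(\text{norm of the errors}+\|\dot V\|_{L^2}+\|\dot\varphi\|_{H^{1/2}}\big).$$
The last two terms are compact relative to $\mathcal Z$, and the homogeneous problem has only the zero solution by Lemma 4.3. They can therefore be dropped, at the cost of a larger constant. Thus $\mathcal Z\le C\delta_1\mathcal Z$, and $\mathcal Z=0$ for small $\delta_1$. ∎

*Proof of Theorem 1.1(iii).* Let $\mathcal P(\bar x)=p_e$. For small $\delta$, condition (1.6) holds. Every limit in (ii) has $|\mathcal P(x_*)-p_e|\le C\delta^2$, and so $|x_*-\bar x|\le C\delta^2/\sigma$. By (7.1), all these limits lie in the class of Lemma 7.1 when $\delta$ is small. They therefore coincide, and the whole family converges. ∎

## References

[1] G. Chen, J. Cheng, A. Vasseur, Y. Wang, Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier–Stokes equations, arXiv:2610.10341.

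[2] S. Chen, Compressible flow and transonic shock in a diverging nozzle, *Comm. Math. Phys.* 289 (2009).

[3] R. Courant, K. O. Friedrichs, *Supersonic Flow and Shock Waves*, Interscience, 1948.

[4] B. Fang, X. Gao, On admissible positions of transonic shocks for steady isothermal Euler flows in a horizontal flat nozzle under vertical gravity, arXiv:2112.02558.

[5] B. Fang, Z. Xin, On admissible locations of transonic shock fronts for steady Euler flows in an almost flat finite nozzle with prescribed receiver pressure, *Comm. Pure Appl. Math.* 74 (2021).

[6] B. Fang, Q. Zhao, Uniqueness of steady 1-D shock solutions in a finite nozzle via vanishing viscosity arguments, *Commun. Pure Appl. Anal.* 20 (2021).

[7] N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, *J. Differential Equations* 31 (1979).

[8] D. Gilbarg, The existence and limit behavior of the one-dimensional shock layer, *Amer. J. Math.* 73 (1951).

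[9] J. Goodman, Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, *Arch. Ration. Mech. Anal.* 121 (1992).

[10] O. Guès, G. Métivier, M. Williams, K. Zumbrun, Navier–Stokes regularization of multidimensional Euler shocks, *Ann. Sci. École Norm. Sup.* 39 (2006).

[11] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[12] J. M. Hong, C.-H. Hsu, W. Liu, Viscous standing asymptotic states of isentropic compressible flows through a nozzle, *Arch. Ration. Mech. Anal.* 196 (2010).

[13] S.-B. Hsu, T.-P. Liu, Nonlinear singular Sturm–Liouville problems and an application to transonic flow through a nozzle, *Comm. Pure Appl. Math.* 43 (1990).

[14] J. Humpherys, G. Lyng, K. Zumbrun, Multidimensional stability of large-amplitude Navier–Stokes shocks, *Arch. Ration. Mech. Anal.* 226 (2017).

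[15] J. Li, Z. Xin, H. Yin, On transonic shocks in a nozzle with variable end pressures, *Comm. Math. Phys.* 291 (2009).

[16] J. Li, Z. Xin, H. Yin, Transonic shocks for the full compressible Euler system in a general two-dimensional de Laval nozzle, *Arch. Ration. Mech. Anal.* 207 (2013).

[17] A. Matsumura, K. Nishihara, On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas, *Japan J. Appl. Math.* 2 (1985).

[18] Y. Wang, Vanishing dissipation limit to planar Euler shock for the full compressible Navier–Stokes equations in $\mathbb R^3$, arXiv:2611.21130.

[19] S. Weng, Z. Xin, Existence and stability of cylindrical transonic shock solutions under three dimensional perturbations, arXiv:2304.02429.

[20] Z. Zhang, Transonic shocks for steady Euler flows with rotating effect in two-dimensional almost flat nozzles, arXiv:2604.17223.
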